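\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{proofofclaim}{\noindent\emph{Proof of the claim.}}{\hfill$\Diamond$\medskip}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[Finite transitive graphs with an excluded minor]{Finite transitive graphs with an excluded minor: polynomial bounds and applications to automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Babai announced in the 1990s that a large finite connected vertex-transitive graph with no $K_h$ minor is either ring-like or a map on the torus. Grohe, Schweitzer and Wiebking later proved three conjectures of Babai on the automorphism groups of arbitrary $K_h$-minor-free graphs. Their proof passes to infinite limits, and they left open the problem of finding explicit bounds. We prove the classification, and its edge-transitive counterpart, with a bound $f(h)$ that is polynomial in $h$. This has the following consequences.
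\begin{itemize}
\item A finite group acting freely on a connected $K_h$-minor-free graph has an abelian subgroup of rank at most $2$ and index at most $2f(h)$.
\item Each composition factor of the automorphism group of a $K_h$-minor-free graph is cyclic, alternating, or a permutation group of degree at most $f(h)$.
\item For $h\ge 9$, we determine exactly which groups whose order has no prime factor up to $2f(h)$ are automorphism groups of $K_h$-minor-free graphs.
\end{itemize}
Thus all three conjectures hold with polynomial bounds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A classification with polynomial bounds}

Long cycles and large toroidal grids are vertex-transitive and have no large clique minor. Babai~\cite{Bab95} announced that they are typical: apart from finitely many exceptions, a finite connected vertex-transitive graph with no $K_h$ minor is a map on the torus or resembles a thickened cycle. To our knowledge, neither a proof nor a bound on the exceptions has been published (see the discussion in~\cite{DM}).

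Babai also made three conjectures on the automorphism groups of arbitrary graphs with an excluded minor~\cite{Bab81,Bab95}. Grohe, Schweitzer and Wiebking~\cite{GSW} proved them by analysing edge-transitive graphs through their infinite limits. This method gives no explicit bounds, and they left open how large the graphs must be for the structure to appear. We show that polynomial size is enough, both in the classification and in the three conjectures.

A vertex-transitive graph $G$ is \emph{$(s,t)$-ring-like} if its vertices can be partitioned into blocks of size $s$, arranged in a cyclic order, so that two conditions hold. Automorphisms permute the blocks by rotations and reflections of this order, and the ends of each edge lie in blocks at most $t$ steps apart.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{intro:main}
There is a function $f(h)=O(h^{2000})$ such that every finite connected vertex-transitive $K_h$-minor-free graph $G$ satisfies one of the following:
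\begin{itemize}
\item $G$ has at most $f(h)$ vertices;
\item $G$ is $(s,t)$-ring-like with $st\le f(h)$;
\item $G$ has an embedding in the torus to which the action of $\Aut(G)$ extends.
\end{itemize}
\end{theorem}

In particular, outside the toroidal case, the treewidth of a finite connected vertex-transitive graph is bounded by a polynomial in the order of its largest clique minor. Theorem~\ref{thm:main} also covers edge-transitive graphs. All our constants are effective. The exponent is certainly not optimal, but it cannot be less than $2$, since a cubic vertex-transitive expander on $n$ vertices only has clique minors of order $O(\sqrt n)$.

We use the same function $f$ in the three applications below.

\subsection{Free actions}

A finite group acting on a closed surface of genus at least $2$ has bounded order, and one acting on the torus is almost abelian. The following is an analogue for excluded minors.

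\begin{theorem}[see Theorem~\ref{thm:free}]\label{intro:free}
A finite group acting freely on the vertices of a connected $K_h$-minor-free graph has an abelian subgroup of index at most $2f(h)$ that is generated by two elements.
\end{theorem}

\subsection{Composition factors}

Stars and cycles show that all alternating groups and all cyclic groups of prime order occur as composition factors of automorphism groups of planar graphs. Babai conjectured that an excluded minor leaves room for only finitely many other simple groups.

\begin{theorem}[see Theorem~\ref{thm:comp}]\label{intro:comp}
If $G$ is $K_h$-minor-free, then each composition factor of $\Aut(G)$ is cyclic, alternating, or isomorphic to a subgroup of the symmetric group of degree $f(h)$.
\end{theorem}

Hence, for a prime $p>f(h)$, the group $\mathrm{PSL}_2(p)$ is not the automorphism group of any $K_h$-minor-free graph. The existence of a group with this property was another of the three conjectures. Theorem~\ref{intro:comp} needs an exponent of at least $4/3$: the incidence graph of the projective plane over $\mathbb F_q$ has $O(q^3)$ edges, and $\mathrm{PSL}_3(q)$ has no faithful action on fewer than $q^2+q+1$ points.

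\subsection{Groups without small prime divisors}

The remaining conjecture says that if $|\Aut(G)|$ has no small prime factor, then $\Aut(G)$ is built from abelian groups by direct and wreath products. We obtain an exact description. Let $\mathcal W$ be the smallest class of finite groups that contains the trivial group, is closed under direct products, and contains the regular wreath product $K\wr A$ whenever $K\in\mathcal W$ and $A$ is an abelian group generated by two elements.

\begin{theorem}[see Theorem~\ref{thm:primes}]\label{intro:primes}
Let $h\ge 9$, and let $\Gamma$ be a finite group such that every prime factor of $|\Gamma|$ exceeds $2f(h)$. Then $\Gamma$ is the automorphism group of a $K_h$-minor-free graph if and only if $\Gamma\in\mathcal W$.
\end{theorem}

\subsection{Overview of the proof of Theorem~\ref{intro:main}}

We adapt the strategy that Esperet, Giocanti and Legrand-Duchesne~\cite{EGL} used for infinite quasi-transitive graphs. They remove separations of order at most $3$ in a canonical way, so that the group still acts on the resulting quasi-4-connected graph. In such a graph a non-planar spot cannot hide behind a small separator. By an argument of Thomassen~\cite{Tho92}, symmetry then repeats that spot throughout a grid, and a large clique minor appears.

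We make the same reduction in the finite setting, and then run the second step in the contrapositive. The Flat Wall Theorem provides one flat region, quasi-4-connectivity makes this region planar, and the group carries it to every vertex.

A locally planar finite graph may still have large genus, and its faces may be too long to be seen locally. We therefore attach a disc only to each short induced non-separating cycle. By the separator theorem, the graph splits into pieces that are small enough to be moved into the planar region. Euler's formula for these pieces shows that the average curvature of the complex is at least a very small negative number. Transitivity allows no curvature just below zero, so the Euler characteristic is non-negative. A short analysis then leaves only the torus.

\subsection{Related work}

The structure theorem of~\cite{EGL} says nothing about finite graphs, since finite torsos are allowed in it. Its authors observe that cycles and toroidal grids prevent any bound on the size of these torsos. MacManus~\cite{Mac} recently studied infinite quasi-transitive graphs that are only quasi-isometric to graphs with an excluded minor.

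Vertex-transitive graphs on a fixed surface were classified by Babai~\cite{Bab91} and Thomassen~\cite{Tho91}, and our curvature computations are in their tradition. The principle that an amenable planar map has mean curvature zero is developed in~\cite{AHNR}. For graphs with a small balanced separator we rely on DeVos and Mohar~\cite{DM}.

The qualitative forms of the three conjectures are theorems of~\cite{GSW}. The reduction to edge-transitive graphs by contracting orbits of edges comes from that paper and from Babai~\cite{Bab74,Bab77}. Grohe, Neuen and Wiebking~\cite{GNW} obtained polynomial bounds for certain vertex stabilisers in the course of their isomorphism test; here we treat the whole group.

\subsection{Organization of the paper}

Section~\ref{sec:prel} states the results that we use. In Section~\ref{sec:sep} we reduce to quasi-4-connected graphs and find a planar region. The classification is proved in Section~\ref{sec:struct}, and Section~\ref{sec:appli} contains the applications. Section~\ref{sec:open} lists open problems.

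\section{Preliminaries}\label{sec:prel}

\subsection{Graphs}

All graphs are finite and simple, and $h\ge5$. For $C\subseteq V(G)$, let $N(C)$ be the set of vertices outside $C$ with a neighbour in $C$. We identify a vertex set with the subgraph that it induces. Two vertices are \emph{twins} if they have the same neighbourhood. A cycle $C$ is \emph{peripheral} if it is induced and $G-C$ is connected. A 3-connected graph is \emph{quasi-4-connected}~\cite{Gro} if deleting three vertices leaves either one component, or two components of which one is a single vertex.

By~\cite{Kos,Thom}, there is an integer $\delta=O(h\sqrt{\log h})$ that bounds the average degree of every $K_h$-minor-free graph. We take $\delta\ge h$. Note also that $K_{h,h}$ has a $K_h$ minor. Repeated application of the separator theorem of~\cite{AST}, as in~\cite{LT}, gives the following.

\begin{theorem}\label{thm:sep}
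There is a constant $c_0$ such that, for every $\ell\ge 1$, every $K_h$-minor-free graph on $n$ vertices has a set of at most $c_0h^{3/2}n/\sqrt\ell$ vertices whose deletion leaves components with at most $\ell$ vertices each.
\end{theorem}

\subsection{Walls}

We use walls, subwalls and pegs as in~\cite{KTW18,KTW20}. The pegs of a wall lie on its outer cycle and correspond to the vertices of degree $2$ of the elementary wall.

\begin{theorem}[\cite{CT}]\label{thm:grid}
There is a constant $c_1$ such that every graph of treewidth at least $c_1R^{10}$ contains an $R$-wall.
\end{theorem}

\begin{theorem}[Flat Wall Theorem, \cite{KTW18}, in the form given in~\cite{KTW20}]\label{thm:flat}
Let $G$ be a $K_h$-minor-free graph containing an $R$-wall, where $R=49152h^{24}(40h^2+r)$. Then there are a set $A$ of at most $12288h^{24}$ vertices, an $r$-wall $W$ in $G-A$, and a separation $(B',B)$ of $G-A$ with the following properties.
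\begin{enumerate}
\item We have $V(W)\subseteq B$. The set $B\cap B'$ lies on the outer cycle of $W$ and contains the pegs.
\item The graph $G[B]$ has a drawing with crossings in a closed disc, with $B\cap B'$ on the boundary in the order given by the outer cycle, in which every edge lies in one of a family of closed discs called \emph{cells}. The boundary of a cell meets the drawing in at most three points, all vertices, called its \emph{nodes}. Distinct cells meet only in nodes.
\end{enumerate}
\end{theorem}

In this situation, let $W'$ be a subwall disjoint from the outer cycle of $W$, and let $D$ be the outer cycle of $W'$. A standard property of flat walls~\cite{RS13,KTW18} is that
\begin{equation}\label{eq:jump}
\text{every path of $G-A$ from $W'-D$ to $W-W'$ meets $D$.}
\end{equation}
Indeed, a path avoiding $D$ would yield two disjoint paths in $G[B]$ joining alternating pegs, which (2) forbids.

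The \emph{interior} of $W'$ is the component of $G-A-D$ containing $W'-D$. The \emph{compass} of $W'$ is the subgraph induced by $D$ and this interior. By~\eqref{eq:jump}, compasses are contained in $G[B]$, and disjoint subwalls have disjoint compasses.

\subsection{Transitive graphs and groups}

\begin{theorem}[\cite{Mad,Wat}]\label{thm:conn}
A connected vertex-transitive graph of degree $d\ge2$ has connectivity at least $2(d+1)/3$. The connectivity of a connected edge-transitive graph equals its minimum degree.
\end{theorem}

\begin{theorem}\label{thm:DM}
Let $G$ be a connected vertex-transitive graph of diameter $D$. Let $Y$ be a non-empty set of at most half of its vertices, and put $\kappa=|N(Y)|$.
\begin{enumerate}
\item \textup{(\cite{BS})} We have $|Y|\le 2D\kappa$.
\item \textup{(\cite{DM})} If $Y\cup N(Y)$ is connected and $D\ge 31(\kappa+1)^2$, then either $|Y|\le 2\kappa^3+\kappa^2$, or $G$ is $(s,t)$-ring-like with $st\le\kappa/2$.
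\end{enumerate}
\end{theorem}

We also recall some classical facts. A finite group acting on the torus or the Klein bottle preserves a flat metric. The lifts of its elements to the plane form a wallpaper group. In a wallpaper group the translations form a normal subgroup isomorphic to $\mathbb Z^2$, with a cyclic or dihedral quotient of order at most $12$. So a finite group acting faithfully on the torus is solvable, and has an abelian subgroup of index at most $12$ generated by two elements.

\section{Separations and planar patches}\label{sec:sep}

A \emph{transitive pair} $(G,\Gamma)$ consists of a connected graph $G$ and a group $\Gamma\le\Aut(G)$ of one of two types.
\begin{itemize}
\item \emph{Type I}: $\Gamma$ is transitive on the vertices. We put $U=V(G)$ and $G_U=G$.
\item \emph{Type II}: $\Gamma$ is transitive on the edges and has two orbits of vertices, and $G$ has no twins. The orbits form a bipartition of $G$, and $U$ denotes an orbit of maximum degree. The graph $G_U$ has vertex set $U$, two vertices being adjacent if they have a common neighbour in $G$.
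\end{itemize}
In both cases $U$ meets every edge of $G$, the graph $G_U$ is connected, and $\Gamma$ is transitive on its vertices. Throughout Sections~\ref{sec:sep} and~\ref{sec:struct}, $(G,\Gamma)$ is a transitive pair and $G$ is $K_h$-minor-free.

\subsection{Balanced separators}

In type II, the degrees in $U$ can be exponential in $h$. The next lemma is our substitute for a degree bound.

\begin{lemma}\label{lem:deg}
Vertices outside $U$ have degree at most $\delta$, and so do all vertices in type I. Every vertex of $G$ is within distance $2$ of at most $\delta^3$ vertices of $U$.
\end{lemma}

\begin{proof}
In type I, the graph is regular of degree at most $\delta$, and the statement follows. In type II, the vertices outside $U$ have the minimum degree $d$, so $d\le\delta$. It remains to bound the degree of $G_U$, and we may assume that $d\ge2$.

Let each vertex outside $U$ choose a pair of its neighbours uniformly at random. The chosen pairs form a graph on $U$ that is a minor of $G$, and therefore has average degree at most $\delta$. Each edge of $G_U$ is chosen with probability at least $1/\binom d2$. Since $G_U$ is regular, its degree is at most $\delta^3/2$.
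\end{proof}

We call the pair \emph{$k$-robust} if, for every set $Z$ of at most $k$ vertices, some component of $G-Z$ contains more than half of $U$. We denote this component by $\beta(Z)$. These components pairwise intersect, so they form a bramble, and $G$ has treewidth at least $k$.

\begin{lemma}\label{lem:robust}
If the pair is not $k$-robust, then either $|U|=O((\delta k)^4)$, or $G_U$ is $(s,t)$-ring-like with $st\le\delta k$.
\end{lemma}

\begin{proof}
Let $Z$ witness that the pair is not $k$-robust. Put $Z'=(Z\cap U)\cup N(Z\setminus U)$ and $\kappa=\delta k$, so that $|Z'|\le\kappa$. Each component of $G_U-Z'$ lies in a component of $G-Z$, and so has at most $|U|/2$ vertices.

We now work in $G_U$, and may assume that $|U|\ge2\kappa$. Some union $Y_0$ of components of $G_U-Z'$ satisfies $|U|/4\le|Y_0|\le|U|/2$. The graph induced by $Y_0\cup N(Y_0)$ has at most $\kappa$ components. Choose one that contains the most vertices of $Y_0$, and let $Y$ be its intersection with $Y_0$. Then $Y\cup N(Y)$ is connected, $|N(Y)|\le\kappa$ and $|Y|\ge|U|/(4\kappa)$. By the two parts of Theorem~\ref{thm:DM}, either $|Y|=O(\kappa^3)$ or $G_U$ is ring-like as required.
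\end{proof}

\subsection{Separations of order three}

The \emph{truncation} of a cubic graph is obtained by replacing each vertex with a triangle. The truncated hexagonal grid is the example used in~\cite{EGL,Gro} to show that separations of order $3$ can cross. For transitive pairs, truncation is the only obstruction to quasi-4-connectivity.

\begin{lemma}\label{lem:q4c}
Suppose that the pair is $6$-robust and that $G$ has minimum degree at least $3$. Then one of the following holds.
\begin{enumerate}
\item $G$ is quasi-4-connected.
\item The pair has type I, $\Gamma$ is not transitive on the edges of $G$, and $G$ is the truncation of a cubic graph $G_0$ on which $\Gamma$ acts transitively on both vertices and edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Robustness implies $|U|>12$. By Theorem~\ref{thm:conn}, $G$ is 3-connected, and in type I it is 4-connected unless it is cubic. So we assume that $G$ is cubic if the pair has type I.

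A \emph{pocket} is a non-empty connected set $C$ that has at most three neighbours and contains at most half of $U$. Let $C$ and $C'$ be intersecting pockets. By submodularity,
\[
|N(C\cap C')|+|N(C\cup C')|\le|N(C)|+|N(C')|\le6 .
\]
The first term is at least $3$, since $G$ is 3-connected. Moreover, $C\cup C'$ is disjoint from $\beta(N(C)\cup N(C'))$. Hence $C\cup C'$ is a pocket. It follows that the maximal pockets are pairwise disjoint. They are permuted by $\Gamma$.

Suppose first that every pocket is a single vertex. Then $G$ has no twins. In type II this is an assumption. In type I, two twins together with one of their neighbours would form a pocket. Now let $|Z|=3$. Each component of $G-Z$ other than $\beta(Z)$ is a single vertex with neighbourhood $Z$, so there is at most one such component. Thus (1) holds.

Suppose now that some pocket contains an edge. If $\Gamma$ were transitive on edges, each edge would lie inside a maximal pocket. Since $G$ is connected, $V(G)$ would then be a pocket, which is false. So $\Gamma$ is not transitive on edges, and the pair has type I. The maximal pockets partition $V(G)$, and the stabiliser of each of them is transitive on it. Hence a maximal pocket $C$ induces a single edge or a cycle.

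If $C$ is an edge, then its ends have a common neighbour, and the resulting triangle is a larger pocket. So $C$ is a cycle, and every vertex has exactly one neighbour outside its own maximal pocket. The edges leaving $C$ therefore have distinct outer ends, which gives $|C|=3$. By 3-connectivity, no two of these triangles are joined by two edges. Contracting the triangles gives $G_0$. The vertices of $G$ correspond to the oriented edges of $G_0$, so (2) holds.
\end{proof}

\subsection{Finding a patch}

A \emph{patch} in $G$ is a connected plane subgraph $K$, whose outer face is bounded by a cycle $\partial K$, such that
\begin{itemize}
\item every edge of $G$ with an end in $K-\partial K$ belongs to $K$, and
\item every bounded face of $K$ is bounded by a peripheral cycle of $G$.
\end{itemize}
Conversely, a peripheral cycle $C$ of $G$ that lies in $K-\partial K$ bounds a face of $K$. Indeed, $C$ has no chord, and it would separate any vertex drawn inside it from $\partial K$.

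\begin{lemma}\label{lem:patch}
There is a function $w(h,\rho)=O((h^{38}\rho)^{10})$ with the following property. If $G$ is quasi-4-connected and has treewidth at least $w(h,\rho)$, then $G$ has a patch $K$ containing a vertex at distance at least $\rho$ from $\partial K$.
\end{lemma}

\begin{proof}
Put $m=\rho+5$. Choose $r=O(h^{14}\rho)$ so that an $r$-wall contains more than $12288h^{24}\delta^3$ pairwise disjoint subwalls, each avoiding the outer cycle and having $m$ concentric layers around a central vertex. Theorems~\ref{thm:grid} and~\ref{thm:flat} give the function $w$, a set $A$ and an $r$-wall $W$.

By Lemma~\ref{lem:deg}, at most $\delta^3|A|$ vertices of $U$ are within distance $2$ of $A$. So one of the subwalls has a compass containing none of them. This compass is connected and $U$ meets each of its edges, so none of its vertices has a neighbour in $A$.

Let $v_0$ be the central vertex of this subwall, and let $C_1,\dots,C_m$ be its concentric cycles, from the inside to the outside. Let $K_j'$ be the compass of the subwall bounded by $C_j$. By~\eqref{eq:jump}, the cycle $C_j$ separates its interior from the rest of $G$, and for $i<j$ this interior contains $K_i'$. In particular, $v_0$ is at distance at least $j$ from $C_j$.

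\begin{claim}
The graph $K'_{m-4}$ is planar.
\end{claim}

\begin{proofofclaim}
Consider a cell. Let $C$ be a component of the graph induced by the vertices drawn in its interior, and suppose that $C$ meets $K'_{m-4}$. In $G-A$, all neighbours of $C$ are nodes of the cell. One of the four cycles $C_{m-3},\dots,C_m$, say $C_j$, avoids these nodes. The wall has four disjoint paths from $C_j$ to its pegs, and one of them also avoids the nodes. If $C$ met $C_j$, it would therefore contain a peg. This is impossible, since the pegs are on the boundary of the disc.

So $C$ lies in the interior bounded by $C_j$, and has no neighbour in $A$. It thus has at most three neighbours in $G$. Since $G$ is quasi-4-connected, $C$ is a single vertex adjacent to three nodes, and the cell contains no second component of this kind. The part of $K'_{m-4}$ in any cell therefore consists of nodes, at most one further vertex, and edges between these. We can redraw it in the cell without crossings.
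\end{proofofclaim}

Fix a plane drawing of $K'_{m-4}$. The parts of the wall inside and outside $C_{m-5}$ attach to this cycle at interlacing vertices. Hence $v_0$ and $C_{m-4}$ lie on different sides of it. Choose the outer face on the side of $C_{m-4}$, and let $K$ consist of everything drawn in the closed disc bounded by $C_{m-5}$. Then $v_0$ is at distance at least $\rho$ from $\partial K=C_{m-5}$, and the first condition on a patch holds.

For the second condition, let $F$ be a bounded face of $K$. Its boundary avoids $C_{m-4}$. Any set of vertices of this boundary that separates a vertex from $C_{m-4}$ in $K'_{m-4}$ also does so in $G$. As $G$ has no cutvertex, $F$ is bounded by a cycle $C$.

Let $J$ be the bridge of $C$ in $K'_{m-4}$ that contains $C_{m-4}$. Since $C$ bounds a face, no two of its bridges overlap. Any bridge other than $J$ would thus have all its attachments in a segment of $C$ between two consecutive attachments of $J$. These two vertices would separate $G$, contrary to 3-connectivity. So $J$ is the only bridge. Every component of $G-K'_{m-4}$ attaches to $C_{m-4}$, and so $C$ is peripheral in $G$.
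\end{proof}

\section{The structure of finite transitive graphs with an excluded minor}\label{sec:struct}

\subsection{Main result}

We say that $(G,\Gamma)$ is \emph{toroidal} if $G$ has an embedding in the torus to which the action of $\Gamma$ extends. Theorem~\ref{intro:main} is the case of type I, with $\Gamma=\Aut(G)$, of the following result.

\begin{theorem}\label{thm:main}
There is a function $f(h)=O(h^{2000})$ such that, for every transitive pair $(G,\Gamma)$ with no $K_h$ minor, one of the following holds:
\begin{enumerate}
\item $|U|\le f(h)$;
\item $G_U$ is $(s,t)$-ring-like with $st\le f(h)$;
\item $(G,\Gamma)$ is toroidal.
\end{enumerate}
\end{theorem}

\subsection{The quasi-4-connected case}

We need a gap for sums of unit fractions. Consider the numbers
\begin{equation}\label{eq:gap}
1-\frac d2+\sum_{i=1}^{j}\frac1{n_i}\quad(j\le d,\ n_i\ge3)
\qquad\text{and}\qquad
-1+\sum_{i=1}^{j}\frac1{n_i}\quad(j\le4),
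\end{equation}
where $d$, $j$ and the $n_i$ are integers. There is an absolute constant $\gamma>0$ such that every negative number of either form is at most $-\gamma$. Indeed, for $d\ge7$ the first expression is at most $-1/6$. In the remaining cases there are at most six unit fractions. Among the sums of a bounded number of unit fractions that lie below a given positive number, there is a largest one, which can be computed by induction on the number of terms.

\begin{proposition}\label{prop:torus}
There is a function $w_0(h)=O(h^{490})$ such that, if $G$ is quasi-4-connected and has treewidth at least $w_0(h)$, then $(G,\Gamma)$ is toroidal.
\end{proposition}

\begin{proof}
Choose an integer $\ell=O(h^{11})$ such that
\begin{equation}\label{eq:ell}
\ell\ge\max(200,\,2\delta^3)\qquad\text{and}\qquad 6c_0\delta^3h^{3/2}<\gamma\sqrt\ell .
\end{equation}
Put $w_0=\max(w(h,2\ell+2),\,4\ell^5)$ and $n=|V(G)|$. Lemma~\ref{lem:patch} gives a patch $K$ with a vertex $v_0$ at distance at least $2\ell+2$ from $\partial K$.

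Call a vertex of $K$ \emph{deep} if its distance from $\partial K$ is greater than $\ell$. Every orbit of $\Gamma$ contains $v_0$ or a neighbour of $v_0$. Consequently,
\begin{equation}\label{eq:move}
\parbox{0.8\textwidth}{every connected set of at most $\ell$ vertices has an image under $\Gamma$ that consists of deep vertices.}
\end{equation}

A \emph{tile} is a peripheral cycle of $G$ of length at most $\ell$. The tiles through a deep vertex are exactly the boundaries of the faces of $K$ at that vertex that have length at most $\ell$. By~\eqref{eq:move}, each edge of $G$ lies in at most two tiles. Moreover, the edges at each vertex can be cyclically ordered so that the tiles through the vertex use distinct pairs of consecutive edges.

Let $X$ be the 2-complex obtained from $G$ by attaching a disc along each tile, and let $\chi$ be its Euler characteristic. The group $\Gamma$ acts on $X$. In type I, if $d$ is the degree and $v$ is any vertex, then
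\begin{equation}\label{eq:chi1}
\chi=n\Big(1-\frac d2+\sum_{T\ni v}\frac1{|T|}\Big),
\end{equation}
where $T$ ranges over tiles. In type II, if $d_1$ and $d_2$ are the two degrees and $e$ is any edge, then
\begin{equation}\label{eq:chi2}
\chi=|E(G)|\Big(-1+\frac1{d_1}+\frac1{d_2}+\sum_{T\ni e}\frac1{|T|}\Big).
\end{equation}

\begin{claim}\label{clm:deg}
The maximum degree of $G$ is at most $2\delta^3$.
\end{claim}

\begin{proofofclaim}
By Lemma~\ref{lem:deg} and~\eqref{eq:move}, it suffices to consider a deep vertex $u\in U$ in type II. Let $d$ be its degree. Each neighbour of $u$ has at least three neighbours, all among the at most $\delta^3$ vertices of $U$ within distance $2$ of $u$. These edges form a bipartite planar graph, so $3d\le2(d+\delta^3)$.
\end{proofofclaim}

\begin{claim}\label{clm:chi}
We have $\chi\ge0$.
\end{claim}

\begin{proofofclaim}
Apply Theorem~\ref{thm:sep}, and make each deleted vertex a part of its own. This partitions $V(G)$ into connected sets of at most $\ell$ vertices. Let $b$ be the number of edges between different parts. Claim~\ref{clm:deg} and~\eqref{eq:ell} give $3b<\gamma n$.

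For a part $P$, let $e(P)$ and $t(P)$ be the numbers of edges and tiles inside $P$, and let $b(P)$ be the number of edges leaving $P$. By~\eqref{eq:move}, we may compute these numbers assuming that $P$ consists of deep vertices. Then $G[P]$ inherits a plane drawing from $K$. Each face of this drawing either contains an edge leaving $P$, or is a bounded face of $K$. In the second case its boundary is a tile. Euler's formula gives
\[
2\le|P|-e(P)+t(P)+b(P).
\]
Summing over all parts, we obtain
\[
0<n-(|E(G)|-b)+\sum_Pt(P)+2b\le\chi+3b .
\]
Hence $\chi>-\gamma n$. The brackets in~\eqref{eq:chi1} and~\eqref{eq:chi2} have the forms in~\eqref{eq:gap}, and $|E(G)|\ge n$. So a negative $\chi$ would be at most $-\gamma n$.
\end{proofofclaim}

\begin{claim}
The complex $X$ is a closed surface.
\end{claim}

\begin{proofofclaim}
It suffices to show that every pair of consecutive edges at a vertex lies in a tile.

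In type II, tiles have length at least $4$. If some edge lay in at most one tile, the bracket in~\eqref{eq:chi2} would be at most $-1+\frac13+\frac13+\frac14<0$. So each edge lies in two tiles, as required.

In type I, suppose that the vertices lie in fewer than $d$ tiles each. Then $1-d/2+(d-1)/3\ge0$ by Claim~\ref{clm:chi}, so $d\le4$. If $d=4$, each vertex lies in exactly three tiles, all of length $3$. If $d=3$, then $G$ has no triangle by quasi-4-connectivity, and each vertex lies in exactly two tiles, both of length $4$.

Call an edge \emph{free} if it lies in only one tile. In both cases, each vertex is incident with exactly two free edges, and these lie in different tiles. When $d=3$, each tile contains exactly one free edge at each of its vertices, so it has two free edges. When $d=4$, there are $n$ tiles and $n$ free edges, and no tile has two free edges, so each tile has one.

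Thus each tile has exactly two edges that it shares with another tile. Since $G$ is connected, the tiles form a single cyclic sequence in which those containing any given vertex are consecutive. This gives $G$ treewidth at most $7$, a contradiction.
\end{proofofclaim}

As $X$ is connected, $\chi\le2$. Suppose that $\chi>0$. In type I we then have $d\le5$, so the bracket in~\eqref{eq:chi1} is a positive rational with denominator at most $2\ell^5$. Hence $n\le4\ell^5$. In type II the degrees are at most $\ell$, and in the same way $|E(G)|\le2\ell^4$. Both bounds contradict the lower bound on the treewidth. So $\chi=0$, and $X$ is a torus or a Klein bottle.

\begin{claim}
The surface $X$ is not a Klein bottle.
\end{claim}

\begin{proofofclaim}
We first show that every cycle $C$ of length at most $\ell$ is contractible in $X$. By~\eqref{eq:move}, we may assume that its vertices are deep. The vertices drawn inside $C$ in $K$ are then deep too, since $C$ separates them from $\partial K$. Every face of $K$ at a deep vertex is bounded by a tile, because $X$ is a closed surface. So $C$ bounds a disc made of tiles.

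Suppose that $X$ is a Klein bottle. Lift $G$ to the plane, and lift $\Gamma$ to a wallpaper group $\widetilde\Gamma$. The deck group $\pi$ is normal in $\widetilde\Gamma$ and contains a glide reflection $g$, with linear part $\sigma$.

The translation subgroup of $\widetilde\Gamma$ has at most $24$ orbits on the vertices of the lifted graph, which is connected. It is therefore generated by translations that move a given vertex by graph distance at most $47$. Since translations commute, these generators move every vertex by at most $100$. One of them, $\tau$, has a vector $u$ with $\sigma u\ne u$. The commutator $\tau g\tau^{-1}g^{-1}$ belongs to $\pi$. It is the non-trivial translation by $u-\sigma u$, and it moves every vertex by at most $200$. So $G$ has a non-contractible closed walk, and hence a non-contractible cycle, of length at most $200\le\ell$. This is a contradiction.
\end{proofofclaim}

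Thus $X$ is a torus on which $\Gamma$ acts, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $k=3w_0(h)$. If the pair is not $k$-robust, then Lemma~\ref{lem:robust} gives (1) or (2), with a bound $O((\delta k)^4)=O(h^{2000})$. So suppose that it is $k$-robust. In particular, $G$ has treewidth at least $k$.

Assume first that $G$ has minimum degree at least $3$, and apply Lemma~\ref{lem:q4c}. If $G$ is quasi-4-connected, then Proposition~\ref{prop:torus} gives (3). Otherwise $G$ is the truncation of $G_0$, and $(G_0,\Gamma)$ is a $w_0$-robust pair of type I with no $K_h$ minor. Since $\Gamma$ is transitive on the edges of $G_0$, Lemma~\ref{lem:q4c} shows that $G_0$ is quasi-4-connected. So $(G_0,\Gamma)$ is toroidal. Replacing each vertex by a small triangle shows that $(G,\Gamma)$ is toroidal as well.

This proves the theorem for type I, since a connected regular graph of degree at most $2$ has treewidth at most $2$. In type II, it remains to consider minimum degree $2$, as minimum degree $1$ would make $G$ a star. Since $G$ has no twins, it is then obtained from $G_U$ by subdividing each edge once. So $(G_U,\Gamma)$ is a pair of type I with no $K_h$ minor. Each of the three outcomes for this pair gives the same outcome for $(G,\Gamma)$. \qed

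\section{Applications}\label{sec:appli}

We write $f=f(h)$, and increase it if necessary so that $f\ge\max(\delta,12)$. Graphs in this section may have coloured vertices, and isomorphisms must preserve the colours. If $C$ is a component of $G-Z$, we refine the colour of each vertex of $C$ by its set of neighbours in $Z$. Two components are \emph{isomorphic over $Z$} if they are isomorphic with these colours. In that case, an automorphism of $G$ of order $2$ exchanges them and fixes all other vertices.

\subsection{Free actions}

\begin{theorem}\label{thm:free}
If a finite group $\Gamma$ acts freely on the vertices of a connected $K_h$-minor-free graph $G$, then $\Gamma$ has an abelian subgroup of index at most $2f$ that is generated by two elements.
\end{theorem}

\begin{proof}
Following Babai~\cite{Bab77}, lift a spanning tree of $G/\Gamma$ to a connected set that contains exactly one vertex of each orbit. Its translates partition $V(G)$. Contracting them gives a connected minor on whose vertices $\Gamma$ acts regularly. Apply Theorem~\ref{thm:main} to this minor.

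In case (1), the trivial subgroup will do. In case (2), the kernel of the action on the blocks acts freely on each block, so it has order at most $f$. Choose $g\in\Gamma$ whose image generates the group of rotations induced on the blocks. Then $\langle g\rangle$ has index at most $2f$. In case (3), there is a suitable subgroup of index at most $12$.
\end{proof}

\subsection{Composition factors}

Call a finite group \emph{large} if it is perfect and has no proper subgroup of index at most $f$. In any action of a large group, an orbit of size at most $f$ is a single point. The main step is a fixed point theorem.

\begin{theorem}\label{thm:fix}
A large group acting on a connected $K_h$-minor-free graph fixes a vertex.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the group and $G$ the graph. We use induction on $|V(G)|$, and may assume that $G$ has an edge. Let $O$ be an orbit of edges, and let $G'=(V(G),O)$.

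If $G'$ is disconnected, contract each of its components in $G$. By induction, $\Gamma$ fixes a vertex of the resulting minor, so it preserves a component of $G'$. By induction again, it fixes a vertex of that component.

So assume that $G'$ is connected. Suppose that $\Gamma$ has two orbits of vertices and that $G'$ has twins. Identifying the vertices in each class of twins gives a smaller connected graph, isomorphic to a subgraph of $G'$. By induction, $\Gamma$ preserves a class of twins. This class is a whole orbit, so $G'$ is complete bipartite. One side has fewer than $h$ vertices, and $\Gamma$ fixes them.

In all remaining cases, $G'$ and the image of $\Gamma$ form a transitive pair, and Theorem~\ref{thm:main} applies. In case (1), $U$ is an orbit of size at most $f$. In case (2), $\Gamma$ acts on the blocks through a solvable group. Being perfect, it preserves each block, and so it has an orbit of size at most $f$. In case (3), the image of $\Gamma$ is solvable and perfect, hence trivial.
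\end{proof}

\begin{theorem}\label{thm:comp}
Let $G$ be a coloured $K_h$-minor-free graph. Each composition factor of $\Aut(G)$ is cyclic, alternating, or isomorphic to a subgroup of the symmetric group of degree $f$.
\end{theorem}

\begin{proof}
We use induction on $|V(G)|$. A connected set $C$ is a \emph{petal} if more than $f$ components of $G-N(C)$ are isomorphic to $C$ over $N(C)$. We call these components the \emph{copies} of $C$. Each copy is adjacent to all of $N(C)$, so $|N(C)|<h$. Let $V_0$ be the set of vertices that lie in no petal.

\begin{claim}
The components of $G-V_0$ are the maximal petals.
\end{claim}

\begin{proofofclaim}
It suffices to show that $N(C)\subseteq V_0$ for each maximal petal $C$. Suppose that a petal $C'$ meets $N(C)$. Since $|N(C')|<h$, some copy $C_1$ of $C$ avoids $N(C')$. This copy is connected and has a neighbour in $C'$, so it is strictly contained in $C'$. An automorphism that maps $C_1$ to $C$ sends $C'$ to a petal strictly containing $C$, a contradiction.
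\end{proofofclaim}

The set $V_0$ is invariant under $\Aut(G)$. Let $L$ be the kernel of the action on $V_0$. It is a direct product of wreath products $\Aut(C)\wr\Sym(m)$, one for each isomorphism class over $V_0$ of components $C$ of $G-V_0$, where $m$ is the size of the class. Each such $C$ is a petal, and so is smaller than $G$. By induction, all composition factors of $L$ are of the required kinds.

Suppose that $\Aut(G)/L$ has a non-abelian composition factor $T$ that does not embed in $\Sym(f)$. Then $T$ has no proper subgroup of index at most $f$. There are a subgroup $\Gamma_1$ of $\Aut(G)$ containing $L$ and a surjection $\Gamma_1\to T$ that is trivial on $L$. Choose a minimal subgroup $\Gamma_0\le\Gamma_1$ that still maps onto $T$.

The commutator subgroup of $\Gamma_0$ also maps onto $T$, so $\Gamma_0$ is perfect. A proper subgroup of $\Gamma_0$ has a proper image in $T$, so its index exceeds $f$. Thus $\Gamma_0$ is large.

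Since $\Gamma_0\not\le L$, it moves some vertex $x\in V_0$. Let $Z$ be the set of vertices fixed by $\Gamma_0$, and let $C$ be the component of $G-Z$ containing $x$. By Theorem~\ref{thm:fix}, $\Gamma_0$ does not preserve $C$. So $C$ has more than $f$ images under $\Gamma_0$, all isomorphic over $Z$. Hence $C$ is a petal, contrary to $x\in V_0$.
\end{proof}

\subsection{Groups without small prime divisors}

Call a finite group \emph{rough} if every prime factor of its order exceeds $2f$. Subgroups and quotients of rough groups are rough. In any action of a rough group, an orbit of size at most $2f$ is a single point.

\begin{lemma}\label{lem:rough}
Let a rough group $\Gamma$ act on a connected $K_h$-minor-free graph $G$. Then there are a normal subgroup $L$ of $\Gamma$ and a partition of $V(G)$ into connected sets such that
\begin{itemize}
\item $\Gamma/L$ is abelian and generated by two elements,
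\item $\Gamma$ permutes the parts transitively, and $L$ is the stabiliser of each part, and
\item each part contains a vertex fixed by $L$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the $\Gamma$-invariant partitions into connected sets in which each part $P$ contains a vertex fixed by its stabiliser $\Gamma_P$. The partition into singletons is one of them. Choose one with as few parts as possible, and let $M$ be the minor obtained by contracting the parts.

Suppose that an edge $PP'$ of $M$ joins two different orbits. The orbit of this edge forms a $K_h$-minor-free graph, so one of the ends, say $P$, has degree at most $\delta$ in it. The group $\Gamma_P$ is transitive on the edges of this orbit at $P$, so the degree is $1$. The orbit therefore forms disjoint stars centred at the images of $P'$. Merge each star into one part. The new part containing $P'$ has stabiliser $\Gamma_{P'}$, so we obtain a partition of the same kind with fewer parts, a contradiction.

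Hence $\Gamma$ is transitive on $V(M)$, and $M$ has degree at most $\delta$. Each $\Gamma_P$ then fixes all neighbours of $P$. As $M$ is connected, all parts have the same stabiliser $L$. The group $\Gamma/L$ acts freely on $M$. Since it is rough, the subgroup given by Theorem~\ref{thm:free} is the whole of $\Gamma/L$.
\end{proof}

\begin{theorem}\label{thm:primes}
If $G$ is a coloured $K_h$-minor-free graph and $\Aut(G)$ is rough, then $\Aut(G)\in\mathcal W$. Conversely, every group in $\mathcal W$ is the automorphism group of an uncoloured $K_9$-minor-free graph.
\end{theorem}

\begin{proof}
We prove the first statement by induction on $|V(G)|$. The group $\Gamma=\Aut(G)$ has odd order. So, for every set $Z$, no two components of $G-Z$ are isomorphic over $Z$. If $G$ is disconnected, then $\Gamma$ is the direct product of the automorphism groups of the components, and we are done.

Let $G$ be connected. Apply Lemma~\ref{lem:rough}, and put $A=\Gamma/L$. The set $Z$ of vertices fixed by $L$ is non-empty and $\Gamma$-invariant. Every vertex stabiliser is contained in $L$. Hence $L$ is the pointwise stabiliser of $Z$, and $A$ acts freely on $Z$. It follows that $L=\prod_C\Aut(C)$, where $C$ ranges over the components of $G-Z$ with their refined colours. Each factor belongs to $\mathcal W$ by induction.

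We claim that $A$ permutes these components freely. Apply Lemma~\ref{lem:rough} to the action of $L$ on a component $C$. As $L$ fixes no vertex of $C$, the resulting partition has more than one part, and hence more than $2f$ parts. Each vertex of $N(C)$ is fixed by $L$, so it has a neighbour in every part. Therefore $0<|N(C)|<h$. The stabiliser of $C$ in $A$ acts freely on $N(C)$ and is rough, so it is trivial. This proves the claim.

Choose representatives $C_1,\dots,C_r$ of the orbits of components, and a lift $g_a\in\Gamma$ of each $a\in A$. For $b\in A$, let $s(b)$ act as $b$ on $Z$ and as $g_{ba}g_a^{-1}$ on each component $g_aC_i$. Then $s(b)$ is an automorphism of $G$, and $s$ is a homomorphism that splits the map $\Gamma\to A$. The group $s(A)$ permutes regularly the factors of $L$ in each orbit. Thus
\[
\Gamma\cong\big(\Aut(C_1)\times\dots\times\Aut(C_r)\big)\wr A\in\mathcal W .
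\]

For the converse, we first realise each group in $\mathcal W$ by a connected coloured graph with a \emph{root}, that is, a vertex with a colour of its own. New colours are used at each step. For the trivial group, take a single vertex. For a direct product, join a new root to the roots of the two graphs.

For $K\wr A$ with $A=\mathbb Z_a\times\mathbb Z_b$, draw the directed Cayley graph of $A$ for its two standard generators on the torus, allowing loops and parallel edges. Subdivide each edge twice, and colour each subdivision vertex by its generator and its position along the edge. This coloured graph has automorphism group $A$. Join each element of $A$ to the root of a separate copy of the graph for $K$, and add a new root adjacent to all elements of $A$. The automorphism group is now $K\wr A$.

Each block of the resulting graph embeds in the torus after the deletion of at most one vertex. Graphs on the torus have no $K_8$ minor, so there is no $K_9$ minor. Finally, if the graph has more than one vertex, number its colours $1,2,\dots$ and replace colour $i$ by two pendant paths of lengths $2i$ and $2i+1$. The original vertices are then those of degree at least $3$, and their colours can be read from the paths. So the automorphism group is unchanged.
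\end{proof}

\section{Open problems}\label{sec:open}

Most of the exponent in Theorem~\ref{intro:main} comes from Theorems~\ref{thm:grid} and~\ref{thm:flat}, which hold for arbitrary graphs. We know of no example that beats the quadratic lower bound.

\begin{problem}
Does Theorem~\ref{intro:main} hold with $f(h)=h^{2+o(1)}$?
\end{problem}

For composition factors, the answer may depend on the particular families of simple groups.

\begin{problem}
What is the least exponent that can be used in Theorem~\ref{intro:comp}?
\end{problem}

Finally, Claim~\ref{clm:chi} uses the fact that the group has only one orbit of vertices or of edges.

\begin{problem}
Let $G$ be a finite $K_h$-minor-free graph with $q$ orbits of vertices. Is there a canonical tree-decomposition of $G$ in which each torso has treewidth polynomial in $h$ and $q$, or embeds in the torus after the deletion of polynomially many vertices?
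\end{problem}

\end{document}
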